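# A short direct proof of the uniqueness of nodal bound states for double-power scalar field equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guo, Ji and Luo proved that $-\Delta u+u=|u|^{p-1}u-\varepsilon|u|^{q-1}u$ has a unique radial bound state with $k$ nodes when $\varepsilon$ is small, depending on $k$. Their proof perturbs Tang's theorem for $\varepsilon=0$. We give a short ODE proof that uses neither Tang's theorem nor any compactness argument. It rests on one Sturm comparison with an explicit function. It works for every $\varepsilon\ge0$ for which bound states exist, so it also reproves Tang's theorem.

## 1. Introduction

Let $N\ge3$, $1<p<\frac{N+2}{N-2}$, $q>1$, $q\ne p$ and $\varepsilon\ge0$. We consider

$$\Delta u+f(u)=0\ \text{ in }\mathbb R^N,\qquad f(s)=-s-\varepsilon|s|^{q-1}s+|s|^{p-1}s. \tag{1}$$

A *bound state with $k\ge0$ nodes* is a radial solution in $H^1\cap L^\infty$ whose profile has exactly $k$ zeros in $(0,\infty)$. The primitive $F(s)=\int_0^sf$ takes a positive value exactly when

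$$\varepsilon<\varepsilon_*:=\sup_{s>0}\ \frac{q+1}{s^{q+1}}\Big(\frac{s^{p+1}}{p+1}-\frac{s^2}2\Big)\in(0,\infty].$$

This condition is necessary for bound states to exist [1].

**Theorem.** *Let $0\le\varepsilon<\varepsilon_*$. For every $k\ge1$, equation (1) has exactly one bound state with $k$ nodes, up to translation and the reflection $u\mapsto-u$. Its linearization has no nonzero radial solution in $H^1$.*

**Previous results.** Existence is due to Cortázar, García-Huidobro and Yarur [6]. Uniqueness was conjectured by Berestycki and Lions [1] for suitable classes of $f$, and by Tang [13] for double powers. The following cases were known.

* Tang [13] proved the case $\varepsilon=0$, by a long induction over the monotone arcs of $u$ that tracks many auxiliary functions.
* Guo, Ji and Luo [8, Theorem 1.1] proved the case $0<\varepsilon<\varepsilon_k$, with a non-explicit $\varepsilon_k$. They use Tang's theorem, a blow-up analysis in three cases, a proof that no node escapes to infinity, convergence in $H^1\cap L^\infty$, and an inverse estimate for the linearization.
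* Cheng and Wang [3] proved the case $q<p$ for all $\varepsilon$. They combine an arc-by-arc comparison, compactness estimates and continuation from Tang's theorem.
* Chen and Wang [2] treated $(p,q)=(2,3)$ in restricted parameter ranges, using the criteria of [5].

**What is new.** We replace both Tang's induction and the perturbation argument by one pointwise inequality, Proposition 5. The resulting theorem contains [8, Theorem 1.1], with the optimal value $\varepsilon_k=\varepsilon_*$ for all $k$. The cases $q<p$ and $q>p$ are treated together. The uniqueness proof uses only textbook facts. For existence we quote [6], exactly as [8] does.

**Credit for ideas.** Deducing uniqueness from the zeros of the shooting variation is the method of Coffman [4], Kwong [9] and McLeod [10], which Tang [13] extended to nodal solutions. Test functions $ru'+\beta u$ with constant $\beta$ appear in [9, 10]. Our variable $\beta$ draws on the comparison at equal heights in [11, 5] and on the multiplier $NF/f$ of Erbe and Tang [7]. Lemma 1(b) is a variant of the Serrin–Tang condition [12]. The two quantities in Lemma 4 are, up to a factor $r^N$, the functions $P$ and $P_1$ of [13].

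## 2. Preliminaries

Fix $\varepsilon\in[0,\varepsilon_*)$ and put

$$\nu=\tfrac{N-2}{2},\qquad G(s)=NF(s)-\nu sf(s).$$

**Lemma 1.** *There are $0<s_0<s_1\le\infty$ with the following properties.*

*(a) $F<0$ on $(0,s_0)$, $F(s_0)=0<f(s_0)$, and $J:=\{s>0: F(s)>0,\ f(s)>0\}=(s_0,s_1)$.*

*(b) $sf(s)/F(s)$ is strictly decreasing on $J$.*

*(c) $G<0$ on $(0,s_0]$. Moreover, $G$ has at most one zero in $J$, and is positive between that zero and $s_1$.*

*Proof.* The function

$$\phi(t)=e^{-(p+1)t}F(e^t)=\tfrac1{p+1}-\tfrac12e^{(1-p)t}-\tfrac{\varepsilon}{q+1}e^{(q-p)t}$$

is strictly concave, tends to $-\infty$ as $t\to-\infty$, and is positive somewhere. So $\{\phi>0\}$ is an interval with a finite left endpoint $\ln s_0$. On this interval $sf/F=p+1+\phi'/\phi$, with $s=e^t$, is strictly decreasing.

For $t\le\ln s_0$ we have $\phi'>0$, that is, $sf>(p+1)F$. Hence $f(s_0)>0$, and $G<(N-\nu(p+1))F\le0$ on $(0,s_0]$. Finally, $G=F\,(N-\nu sf/F)$ on $J$. All the assertions follow. ∎

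The next two lemmas are standard.

**Lemma 2.** *Suppose $y''+\frac{N-1}ry'=c(r)y$, where $c(r)\to1$ as $r\to\infty$. Then either $yy'>0$ for all large $r$, or $y^2+y'^2=O(e^{-r})$.*

*Proof.* Put $m=-r^{N-1}yy'$. For large $r$ we have $-m'\ge r^{N-1}(y'^2+y^2/4)\ge|m|$. So either $m<0$ eventually, or $0\le m=O(e^{-r})$. In the second case $\int_r^\infty(y^2+y'^2)=O(e^{-r})$. This suffices, since $|(y^2+y'^2)'|\le C(y^2+y'^2)$. ∎

Let $u=u_\alpha$ solve

$$u''+\tfrac{N-1}{r}u'+f(u)=0,\qquad u(0)=\alpha>0,\quad u'(0)=0. \tag{2}$$

Since $f\in C^1$, the zeros of $u$ are simple, and $(u,u')$ depends on $\alpha$ in a $C^1$ manner on bounded intervals.

By elliptic regularity and the decay of radial $H^1$ functions, a bound state is, up to translation and sign, a solution of (2) that tends to $0$. Conversely, such a solution and its derivative decay exponentially by Lemma 2, so it lies in $H^1\cap L^\infty$.

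The energy $E=\frac12u'^2+F(u)$ satisfies $E'=-\frac{N-1}ru'^2$. It is strictly decreasing unless $u$ is constant.

**Lemma 3.** *(a) If $\alpha\in J$, then $u$ is global and $|u|<\alpha$ for $r>0$. Each critical point at which $E>0$ is a nondegenerate local maximum of $|u|$, with $|u|\in J$.*

*(b) If $u$ is a bound state, then $E>0$ everywhere and $\alpha\in J$.*

*(c) If $\alpha\in J$, $E\ge0$ everywhere, and $u$ has finitely many zeros, then $u$ is a bound state.*

*Proof.* Let $u$ be nonconstant. Then $Nu''(0)=-f(\alpha)\ne0$. Also $|u(r)|\ne\alpha$ for $r>0$, because $F(u(r))\le E(r)<F(\alpha)$. So for all $r>0$ we have $|u|<\alpha$ if $f(\alpha)>0$, and $u>\alpha$ if $f(\alpha)<0$.

(a) At a critical point with $E>0$ we have $F(u)>0$. Hence $|u|\in J$ and $uu''<0$.

(b) Since $E(\infty)=0$, we have $E>0$, and in particular $F(\alpha)>0$. Since $u\to0$, we have $f(\alpha)>0$.

(c) Strict monotonicity gives $E>0$. By (a), $u$ is eventually monotone, with a limit $\ell\in[-\alpha,\alpha]$. As $E$ converges, $u'\to0$. Thus $F(\ell)\ge0$, and $f(\ell)=0$ by (2). Lemma 1(a) forces $\ell=0$. ∎

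## 3. The comparison function

In Sections 3 and 4, $u=u_\alpha$ is a bound state with $k\ge0$ nodes. By Lemma 3, each of its $k+1$ nodal intervals contains exactly one critical point. Call these points $0=c_0<\dots<c_k$.

From now on $f,F,G$ and their derivatives $f_u,G_u$ are evaluated at $u(r)$ unless an argument is shown, and a prime means $d/dr$. Put

$$Ly=y''+\tfrac{N-1}ry'+f_uy,\qquad w=ru'+\nu u,$$

$$a=uf,\qquad b=uf+u^2f_u,\qquad A=u'^2+\frac{2\nu uu'}{r},\qquad D=A+a.$$

The function $A$ extends continuously to $r=0$, with $A(0)=-2\nu a/N<0$ and $D(0)=2a/N>0$. Equation (2) gives $w'=-rf-\nu u'$, and direct calculation gives

$$G=NF-\nu a,\qquad uG_u=Na-\nu b,\qquad uLu=b-2a,\qquad Lw=-G_u, \tag{3}$$

$$w^2=r^2A+\nu^2u^2,\qquad wu'-uw'=rD, \tag{4}$$

$$\big(r^N(A+2F)\big)'=2r^{N-1}G,\qquad (r^ND)'=r^{N-1}(2a+ru'Lu). \tag{5}$$

The first identity in (5) is Pohozaev's. Since $|u|<s_1$, Lemma 1(a) and (b) give

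$$a>0\quad\text{and}\quad Fb\le a^2\qquad\text{wherever }F>0. \tag{6}$$

**Lemma 4.** *For $r>0$ we have $A+2F>0$. Wherever $A\le0$, we have $F>0$ and $D>0$.*

*Proof.* Let $P=r^N(A+2F)=2r^NE+2\nu r^{N-1}uu'$. It is positive at every $r>0$ where $uu'\ge0$.

The remaining points form intervals running from some $c_i$ to the next zero of $u$, or to $\infty$. At both ends of such an interval $P\ge0$. Inside it $|u|$ decreases strictly. By (5) and Lemma 1(c), $P'$ is therefore either negative throughout, or first positive and then negative. So $P>0$ inside. In particular, $A\le0$ implies $F>0$.

Suppose there is a point with $A\le0$ and $D\le0$, and let $r_1>0$ be the first one. There $A\le-a<0$, so $D>0$ just to the left of $r_1$. Hence $D=0$ and $(r^ND)'\le0$ at $r_1$.

On the other hand, at $r_1$ we have $a=-A<2F$, so (6) gives $uLu=b-2a<0$. Also $uu'<0$, because $A<0$. Thus $u'Lu>0$, and (5) gives $(r^ND)'>0$, a contradiction. ∎

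By Lemma 4, the following three regions partition $[0,\infty)$. Define

$$\beta=\begin{cases}0&\text{in region I: }\ F\le0\quad(\text{so }A>0),\\[3pt] \dfrac{NF}{a}&\text{in region II: }\ F>0,\ A\ge0,\\[8pt] \dfrac{NF+\nu A}{a+A}&\text{in region III: }\ A<0\quad(\text{so }F>0,\ D>0).\end{cases}$$

Put $\kappa=\beta-\nu$. Then $G=\kappa a$ in II and $G=\kappa D$ in III. Our comparison function is

$$\xi=ru'+\beta u=w+\kappa u.$$

In place of its derivative we use a function $\eta$ satisfying

$$w\eta-w'\xi=rG. \tag{7}$$

In I and II we have $w\ne0$ by (4), so (7) defines $\eta$. In III we set $\eta=w'+\kappa u'$, which satisfies (7) by (4).

*Motivation (not used below).* Compare $u$ with a nearby solution at points where a chosen quantity takes the same value. We choose $u$ in I, $r^NF(u)$ in II, and $ru'/u$ in III. Then $(\xi,\eta)$ is the direction in which a perturbation of $(u,u')$ leaves the Pohozaev function $P$ unchanged to first order.

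The regions meet only where $|u|=s_0$ or $A=0$, and there are finitely many such points. For $|u|=s_0$ this follows from piecewise strict monotonicity. The zeros of $A=u'(ru'+2\nu u)/r$ form a compact subset of $\{r>0:F>0\}$. There both factors have only simple zeros, by Lemma 3 and the identity $(ru'+2\nu u)'=-rf$.

At each interface the formulas for $\beta$ agree and $w\ne0$. So $\xi$ and $\eta$ are continuous on $[0,\infty)$ and piecewise $C^1$ on $(0,\infty)$. Also $\xi(0)>0$, because $NF+\nu A=2F+\nu(A+2F)$.

**Proposition 5.** *Away from the interfaces,*

$$Q:=\xi\Big(\eta'+\frac{N-1}r\eta+f_u\xi\Big)+\eta(\eta-\xi')\le0,$$

*and $Q<0$ for all large $r$.*

*Proof.* Write $M=\eta'+\frac{N-1}r\eta+f_u\xi$, so that $Q=\xi M+\eta(\eta-\xi')$. Multiply (7) by $r^{N-1}$, differentiate, and use $Lw=-G_u$. This gives

$$wM+w'(\eta-\xi')=NG+(ru'-\xi)G_u=NG-\beta uG_u. \tag{8}$$

By (7) and (8),

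$$wQ=\xi(NG-\beta uG_u)+rG(\eta-\xi').$$

By (7) and (4), $w(\eta-\xi')=r(G-\kappa D)-\beta'uw$. Therefore

$$w^2Q=w\xi\,(NG-\beta uG_u)+r^2G\,(G-\kappa D)-rGuw\beta'. \tag{9}$$

*Region I.* Here $\beta=0$, $w\xi=r^2(u'^2+A)/2$ and $G-\kappa D=NF+\nu A$. So (9) reads

$$w^2Q=r^2G\,\big[NE+(N-1)A\big].$$

The bracket is positive. By Lemma 1(c), $G\le0$, with equality only where $u=0$. All large $r$ lie in this region.

*Region II.* Put $\Lambda=Na-\beta b=N(a^2-Fb)/a$, which is nonnegative by (6). Differentiating $\beta a=NF$ gives $au\beta'=\Lambda u'$. From $G=\kappa a$ and (3) we get

$$NG-\beta uG_u=-\nu\Lambda,\qquad G-\kappa D=-\kappa A.$$

Since $\nu\xi+\kappa ru'=\beta w$, formula (9) becomes

$$w^2Q=-\Lambda w(\nu\xi+\kappa ru')-r^2\kappa^2aA=-\beta\Lambda w^2-r^2\kappa^2aA\le0.$$

*Region III.* Here $\eta-\xi'=-\kappa'u$ and $M=Lw+\kappa Lu+\kappa'u'$. By (8) and (3),

$$\begin{aligned}Q&=\big[wM+w'(\eta-\xi')\big]+\kappa\big[uM+u'(\eta-\xi')\big]\\&=NG-(\beta+\kappa)uG_u+\kappa^2(b-2a)\\&=N^2F-2N\beta a+\beta^2b-2\kappa^2a.\end{aligned}$$

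Now use $b\le a^2/F$ and $NF-\beta a=G-\kappa a=\kappa A$:

$$Q\le\frac{(NF-\beta a)^2}{F}-2\kappa^2a=\frac{\kappa^2}{F}\,(A^2-2Fa).$$

By Lemma 4, $0<-A<2F$ and $-A<a$. So $A^2<2Fa$ and $Q\le0$. ∎

**Lemma 6.** *The function $\xi$ has at most $k+1$ zeros, and its one-sided derivatives at these zeros are nonzero. The quotient $\eta/\xi$ is bounded for large $r$.*

*Proof.* In I we have $\xi=ru'\ne0$, because $A>0$. At a zero of $\xi$ we have $w=-\kappa u$. In II, (7) then gives $u\eta=-ra$. In III, $u\eta=uw'-wu'=-rD$. In both cases $u\eta<0$.

At such a zero, $Q\le0$ gives $\eta\xi'\ge\eta^2>0$ for both one-sided derivatives. So $u\xi'<0$, and $\xi/u$ can cross zero only downwards. Hence $\xi$ vanishes at most once in each of the $k+1$ nodal intervals of $u$.

For large $r$, $E>0$ gives $u'^2>-2F\ge u^2/2$. Thus $w\sim ru'$, $w'=O(r|u'|)$ and $G=O(u'^2)$. So $\eta/\xi=w'/w+G/(wu')$ is bounded. ∎

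## 4. Counting the zeros of the variation

Let $v=\partial_\alpha u_\alpha$. It satisfies $Lv=0$, $v(0)=1$, $v'(0)=0$, and its zeros are simple.

**Proposition 7.** *The function $v$ has exactly $k+1$ zeros. For all large $r$ we have $uv<0$ and $uv'<0$.*

*Proof.* *Lower bound: comparison with $u'$.* Put $c_{k+1}=\infty$, and suppose that $v$ has no zero in some interval $(c_i,c_{i+1})$. On this interval put $y=|u'|$ and $z=|v|$. Then $Ly=(N-1)y/r^2$ and $Lz=0$. So $W=r^{N-1}(y'z-yz')$ satisfies

$$W(c_i+)\ge0,\qquad W'=(N-1)r^{N-3}yz>0,\qquad (z/y)'=-\frac{W}{r^{N-1}y^2}.$$

The integral of $r^{1-N}y^{-2}$ diverges at $c_{i+1}$. Indeed, $y=O(c_{i+1}-r)$ if $i<k$, and $y$ decays exponentially if $i=k$. Hence $z/y\to-\infty$, which is absurd. So $v$ has at least $k+1$ zeros.

*Upper bound: comparison with $\xi$.* The zeros $\rho_1<\dots<\rho_l$ of $\xi$, where $l\le k+1$, cut $[0,\infty)$ into the $l+1$ intervals $[0,\rho_1),[\rho_1,\rho_2),\dots,[\rho_l,\infty)$. In the interior of each, the function

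$$\Phi=r^{N-1}v\Big(v'-\frac\eta\xi v\Big)$$

is continuous and piecewise $C^1$. It satisfies the Picone identity

$$\Phi'=r^{N-1}\Big[\Big(v'-\frac\eta\xi v\Big)^2-\frac{Qv^2}{\xi^2}\Big]\ge0.$$

At an interior zero of $v$, the function $\Phi$ vanishes and is locally strictly increasing, so it is negative just before. Hence no zero of $v$ can follow a point $\tau$ of the same interval with $\Phi(\tau+)=0$.

Now $\Phi(\tau+)=0$ holds for $\tau=0$ and for every zero $\tau$ of $v$. This includes the case $\tau=\rho_i$, where $v^2/\xi\to0$ by Lemma 6. So $v$ has no zero in the first interval, and at most one in each of the others. Together with the lower bound, this shows that $l=k+1$, that $v$ has exactly $k+1$ zeros, and that one of them lies in the last interval.

*Behaviour at infinity.* Beyond that zero $\Phi\ge0$. Since $Q<0$ for large $r$, $\Phi$ is eventually strictly increasing, so it does not tend to $0$. As $\eta/\xi$ is bounded, $v^2+v'^2$ cannot decay exponentially. By Lemma 2, $vv'>0$ for large $r$. Finally, $u$ has the eventual sign $(-1)^k$, and $v$ has the eventual sign $(-1)^{k+1}$. ∎

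## 5. Proof of the theorem

For $\gamma\in J$, let $Z(\gamma)\in\{0,1,\dots,\infty\}$ be the number of zeros of $u_\gamma$.

**Lemma 8.** *Let $u_\alpha$ be a bound state with $j\ge0$ nodes. For $\gamma$ close to $\alpha$, we have $Z(\gamma)=j$ if $\gamma<\alpha$, and $Z(\gamma)>j$ if $\gamma>\alpha$.*

*Proof.* Put $y=(-1)^ju_\alpha$, $\tilde y=(-1)^ju_\gamma$ and $d=(y-\tilde y)/(\gamma-\alpha)$. Choose $\delta\in(0,s_0)$ such that $f$ is decreasing on $[0,\delta]$. By Proposition 7, we can choose $R$ such that

$$0<y<\delta,\qquad y'<0,\qquad (-1)^jv<0,\qquad (-1)^jv'<0\qquad\text{on }[R,\infty).$$

For $\gamma\ne\alpha$ close to $\alpha$, the function $\tilde y$ has exactly $j$ zeros in $[0,R]$, and

$$0<\tilde y(R)<\delta,\qquad\tilde y'(R)<0,\qquad d(R)>0,\qquad d'(R)>0.$$

As long as $\tilde y$ stays in $[0,\delta]$ after $R$, the quantity

$$(r^{N-1}d')'=-r^{N-1}\,\frac{f(y)-f(\tilde y)}{\gamma-\alpha}$$

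has the sign of $d$. So $d$ keeps increasing, and $d\ge d(R)>0$.

If $\gamma>\alpha$, this says $\tilde y\le y-(\gamma-\alpha)d(R)$. Since $y<\delta$ and $y\to0$, the function $\tilde y$ must reach $0$.

If $\gamma<\alpha$, suppose that $\tilde y$ has a first zero $r_0>R$. Its energy is positive at $r_0$, hence on $[R,r_0]$. By Lemma 3(a), it has no critical point there with $\tilde y\le\delta$, so it decreases on $[R,r_0]$. Then $d(r_0)>0$, that is, $\tilde y(r_0)>y(r_0)>0$, a contradiction. ∎

**Uniqueness.** Suppose that $\alpha_1<\alpha_2$ both give bound states with $k$ nodes. By Lemma 3(b), $[\alpha_1,\alpha_2]\subset J$. Put

$$\alpha=\inf\{\gamma\in(\alpha_1,\alpha_2]:Z(\gamma)\le k\}.$$

By Lemma 8, $\alpha>\alpha_1$. By definition, $Z>k$ on $(\alpha_1,\alpha)$. Simple zeros persist under perturbation, so $\{Z>k\}$ is open and $Z(\alpha)\le k$. There are two cases.

* The energy of $u_\alpha$ is negative at some $R$. The same then holds for nearby solutions, which therefore have no zero in $[R,\infty)$. So $Z$ is constant near $\alpha$.
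* The energy of $u_\alpha$ is nonnegative everywhere. Then $u_\alpha$ is a bound state by Lemma 3(c). By Lemma 8, $Z=Z(\alpha)$ just to the left of $\alpha$.

Both cases contradict $Z>k$ on $(\alpha_1,\alpha)$.

**Nondegeneracy.** A radial $H^1$ solution of the linearized equation is regular at the origin, so it is a multiple of $v$. By Proposition 7, $|v|$ is eventually increasing. So the multiple is zero.

**Existence.** For the Laplacian and odd $f\in C^1$, [6, Theorem 1.1 and Remark 1.2] gives the following statement.

> Assume that $F<0$ on $(0,s_0)$, $F(s_0)=0$ and $f>0$ on $(s_0,s_1)$. Assume also that either $s_1<\infty$ and $f(s_1)=0$, or $s_1=\infty$ and $\limsup_{s\to\infty}sf(s)/F(s)<\frac{2N}{N-2}$. Then for each $k\ge1$ there is a radial solution of $\Delta u+f(u)=0$ that tends to $0$ and has exactly $k$ zeros in $(0,\infty)$.

The first assumption is Lemma 1(a). If $s_1<\infty$, then $F(s_1)>0$, so $f(s_1)=0$ by the definition of $J$. If $s_1=\infty$, then $q<p$ or $\varepsilon=0$, and $sf/F\to p+1<\frac{2N}{N-2}$. This completes the proof. ∎

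**Remark.** The uniqueness proof uses only that $f$ is odd and $C^1$, has derivative $-1$ at $0$, and satisfies the conclusions of Lemma 1. In particular, when $q>p$ and $0<\varepsilon<\varepsilon_*$, the theorem needs no upper bound on $p$. In that case $F(s)/s^2$ has positive derivative on $(0,s_0]$. So $sf>2F$ and $G<2F\le0$ there, which gives Lemma 1(c). Existence holds because $s_1<\infty$. This covers the odd cubic nonlinearity of [2] in every dimension $N\ge3$.
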